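\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The Strong Viterbo Conjecture With Central Symmetry In Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all normalized symplectic capacities coincide on every centrally symmetric convex body in $\R^4$. The same holds for every convex body in $\C^2$ that is invariant under a non-trivial root of unity. In particular, these bodies satisfy Viterbo's inequality, which answers a question of Haim-Kislev--Ostrover in dimension four. The main ingredient is a non-perturbative criterion, in terms of periodic orbits, for an area-preserving disk map to be generated by an almost non-negative Hamiltonian.
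\end{abstract}
\maketitle

\section{Introduction}

Every normalized symplectic capacity of a convex body $X\subset\R^{2n}$ lies between its Gromov width $c_G(X)$ and its cylindrical capacity $c_Z(X)$. One such capacity is the Ekeland--Hofer--Zehnder capacity, which equals the least action $\sys(X)$ of a closed characteristic on $\partial X$. Viterbo's volume--capacity conjecture \cite{Vit} would follow from the statement that there is no room between the two extremes.

\begin{conjecture}[Strong Viterbo]\label{conj:strong}
Every convex body $X\subset\R^{2n}$ satisfies $c_G(X)=c_Z(X)$.
\end{conjecture}

This is known near the ball \cite{Ed,ABE} and under circle or torus symmetry \cite{GHR,MRV}. It was recently proved for Lagrangian products of centrally symmetric bodies \cite{OAI,TZ}. In dimension four, Abbondandolo--Edtmair--Kang \cite{AEK} showed that $\sys(X)=c_Z(X)$ always holds. However, Haim-Kislev--Ostrover \cite{HKO} found a convex body in $\R^4$ with $\sys(X)^2>2\vol(X)$, so both conjectures are false in general. Their example is not centrally symmetric, and the symmetric case is the one tied to Mahler's problem \cite{AKO}.

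\begin{question}[{\cite{HKO}}]\label{qu:HKO}
Does Viterbo's inequality hold under central symmetry?
\end{question}

The closest earlier result is due to Chaidez--Tanny \cite{CT}. They proved the inequality in $\R^4$ for bodies invariant under the quaternion group, and reduced the case of $i$-invariant bodies to a conjecture on Finsler metrics. They also asked whether the Gromov width equals the systole under quaternionic symmetry. In this paper we show that invariance under $-1$ is already enough, for both conjectures.

\begin{thm}[Symmetric Strong Viterbo]\label{thm:main}
Let $k\ge2$ and let $X\subset\C^2$ be a convex body with $e^{2\pi i/k}X=X$. Then
\[
c_G(X)=\sys(X)=c_Z(X).
\]
In particular, all normalized capacities agree on centrally symmetric convex bodies in $\R^4$.
\end{thm}

No regularity is assumed, and by \cite{HKO} the condition $k\ge 2$ is necessary. Comparing $X$ with an embedded ball gives the volume inequality.

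\begin{cor}[Symmetric Viterbo Inequality]\label{cor:vol}
Every body as in Theorem \ref{thm:main} satisfies $\sys(X)^2\le2\vol(X)$.
\end{cor}

This answers Question \ref{qu:HKO} in dimension four. It also answers the capacity question of \cite{CT} and makes their $i$-symmetric inequality unconditional.

\subsection{From Convex Bodies To Disk Maps}
Edtmair \cite{Ed} showed that one can embed a ball in $X$ by generating the return map of a disk-like surface of section by a non-negative Hamiltonian. He found such Hamiltonians for maps that are $C^1$-close to the identity or radially monotone. Our main technical result needs only a lower bound on rotation.

Put $\omega=dx\wedge dy$ and $\lambda=\frac12(x\,dy-y\,dx)$. A $1$-periodic Hamiltonian $H$ on $\R^2$ has vector field $V_H$ with $\iota_{V_H}\omega=dH$, flow $\phi^t$, and time-one map $\phi$. Its \emph{action function} is
\[
a(x)=\int_0^1\big(\lambda(V_H)+H\big)(\phi^tx)\,dt .
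\]
The action $\A$ of a finite invariant set is the sum of $a$ over its points, and the \emph{mean action} is the average. Actions of multiply covered orbits are counted with multiplicity. The trajectories of a finite invariant set form a braid, whose \emph{writhe} is its exponent sum. Counterclockwise half twists count as positive.

The \emph{turning} of a tangent vector along an orbit segment is the angle through which the linearized flow rotates it, divided by $2\pi$. If the segment has $n$ steps, the \emph{shifted turning} is $n$ plus the turning. An orbit $\gamma$ of period $q$ has a rotation number $r(\gamma)$, the asymptotic turning per circuit, and we put
\[
\rho(\gamma)=q+r(\gamma).
\]

\begin{definition}[Admissible]
Let $D$ be the open round disk of area $c$. We call $H$ \emph{admissible} if it is supported in a closed concentric disk $D_1\subset D$ and the following hold.
\begin{itemize}
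\item[(A1)] All periodic orbits in $\Int D_1$ are non-degenerate.
\item[(A2)] All periodic orbits have $\rho>1/2$.
\item[(A3)] There are $\rho_0,C_0>0$ such that every vector has shifted turning at least $\rho_0n-C_0$ along every segment of $n$ steps.
\end{itemize}
A prime orbit of period $q$ is \emph{exceptional} if $\rho<1$ and its braid has writhe at least $q-1$.
\end{definition}

Let $\nu(\phi)$ be the infimum of those $\epsilon>0$ for which $\phi$ is generated by a $1$-periodic Hamiltonian $G\ge-\epsilon$ with compact support in $D$.

\begin{thm}[Positivity Criterion]\label{thm:criterion}
Let $H$ be admissible and let $\epsilon\ge0$. If every exceptional orbit has mean action at least $-\epsilon$, then $\nu(\phi)\le\epsilon$.
\end{thm}

For the return map of a symmetric convex body, we will see that exceptional orbits are fixed points. Their actions are then controlled by the systole.

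\subsection{Idea Of The Proof}
If $\nu(\phi)>\epsilon$, Sullivan's duality \cite{Sul} gives a closed positive current of negative area. We replace it by a sequence of braids with many strands that are quasipositive up to a controlled defect. We then turn one of these into a quasipositive braid of periodic orbits of a perturbation of $\phi$. The perturbation is small in Hofer's norm. It is not $C^1$-small, but it keeps $\rho$ positive.

The resulting braid bounds a holomorphic curve. Positivity of $\rho$ acts as a Fano condition, and we deform the curve, in the spirit of Mori's bend-and-break, until a curve with a single exceptional end remains. The deformation step adapts Shevchishin's saddle point argument \cite{She} to punctured curves. Our discretization is in the spirit of Lax \cite{Lax}, and our rearrangements of braids are modeled on Sikorav's trick in Hofer geometry \cite{Sik}.

\subsection{Questions On Optimizers And Higher Dimensions}
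Our argument is four-dimensional and says nothing about Question \ref{qu:HKO} for $n\ge3$. In dimension four, it shows that a symmetric body with equality in Corollary \ref{cor:vol} can be filled by one ball up to arbitrarily small volume. This suggests the following extension of a conjecture in \cite{CT}.

\begin{question}
Is the interior of such a body symplectomorphic to an open ball?
\end{question}

\subsection*{Outline}
Sections \ref{sec:braids} and \ref{sec:curves} develop the tools we need on braids and holomorphic curves. Theorem \ref{thm:criterion} is proved in Section \ref{sec:criterion}, and Theorem \ref{thm:main} in Section \ref{sec:applications}.

\section{Braids And Disk Maps}\label{sec:braids}

In this section, we measure how far a braid is from being quasipositive, and we list operations that change this measure only slightly.

\subsection{The Defect}
A braid is \emph{quasipositive} if it is a product of conjugates of the positive generators $\sigma_i$. Given an oriented simple closed curve through some points of a configuration, the associated \emph{shift} moves each of these points to the next one along the curve. A shift with one moving point is a \emph{push}. Counterclockwise pushes are quasipositive. So are counterclockwise shifts along curves that enclose no points, since they are conjugate to $\sigma_1\cdots\sigma_{m-1}$.

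By rerouting the last point, one writes any shift as a counterclockwise shift enclosing no points, times a push with the orientation of the original curve. In particular, all counterclockwise shifts are quasipositive.

\begin{definition}[Defect]
The \emph{defect} $\df(b)$ is the least $\ell$ such that $b$ is a product of quasipositive braids and $\ell$ clockwise pushes. We put $\|b\|=\df(b)+\df(b^{-1})$.
\end{definition}

The defect is subadditive and conjugation invariant, and every shift has norm at most one. The distance $\|b^{-1}b'\|$ is bi-invariant, and the defect is $1$-Lipschitz for it.

\begin{lemma}[Outer Strand]\label{lem:rim}
Let $b\in B_N$ have defect $\ell$. Add a strand that circles all the others $\ell$ times counterclockwise. The resulting braid is quasipositive.
\end{lemma}

\begin{proof}
One circuit is the braid $\zeta=\sigma_N\cdots\sigma_1\sigma_1\cdots\sigma_N$, which commutes with $B_N$. It therefore suffices to show that $\zeta p^{-1}$ is quasipositive for every counterclockwise push $p\in B_N$. Up to conjugation, $p=\sigma_{N-1}\cdots\sigma_i\sigma_i\cdots\sigma_{N-1}$. Then $\zeta$ is obtained from $\sigma_Np\sigma_N$ by inserting positive generators, and $\sigma_N\cdot p\sigma_Np^{-1}$ is quasipositive.
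\end{proof}

By the Alexander trick, a compactly supported homeomorphism of the plane determines a braid on each of its finite invariant sets.

\begin{lemma}[Discretization]\label{lem:lax}
Let $\alpha$ be an area form of mass one on $\bar D$. Let $g$ be generated, with respect to $\alpha$, by a Hamiltonian $G\ge-n$ with compact support in $D$. Then there are compactly supported homeomorphisms $h_j$ of $D$ converging uniformly to the identity, and finite $h_jg$-invariant sets $P_j$ equidistributing to $\alpha$, whose braids have defect at most $(n+o(1))\#P_j$.
\end{lemma}

\begin{proof}
By Moser's theorem, we may assume that $\alpha$ is Lebesgue measure on a round disk. Let $\chi$ be a radial non-increasing cutoff equal to one on the support of $G$. By convolution, $G+n\chi\ge0$ is a $C^2$-limit of finite non-negative combinations of radial non-increasing bumps with various centers. By the Trotter formula, $g$ is a uniform limit of finite compositions of monotone radial twists. The clockwise ones are generated by multiples of $-\chi$, and their heights add up to $n$.

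Consider one twist in such a composition, generated by $f(A)$, where $A$ is the area enclosed by a circle about its center. Put $m$ equally spaced points on each circle $A=i/m$ in its disk, and complete them outside that disk to an equidistributed set of $m^2$ points. Round the angle of rotation of each circle towards zero to a multiple of $2\pi/m$. The resulting twist converges to the original one as $m\to\infty$. Its braid consists of at most
\[
\sum_i m\,|f'(i/m)|=m^2\big(\max|f|+o(1)\big)
\]
shifts, all in the direction of the twist.

Any two equidistributing sequences of sets of the same cardinality are matched by homeomorphisms tending to the identity. Indeed, cut the disk into many vertical strips, and each strip into many cells, containing prescribed and nearly equal numbers of points. The cuts for the two sequences have the same limit. So one can match the cells by a small homeomorphism, and then match the points within each cell.

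Use these homeomorphisms to conjugate all the rounded twists so that they preserve one common set. Compose them and pass to a diagonal sequence.
\end{proof}

\subsection{Cheap Moves}
A configuration with distinct $x$-coordinates is joined to the standard configuration by the straight path that preserves their order. In this way, every generic path of configurations defines a braid, even if it is not closed.

We fix the total number of points as follows. There are $M$ stationary points to the left of all motion, the \emph{store}, and further stationary points to the right, the \emph{reserve}. To add or delete a point means to take it from or return it to the reserve. A \emph{store braid} is a braid on the first $M$ strands. Store braids commute with the braids of all motions to their right.

Write $\phi[P]$ for the path $t\mapsto\phi^t(P)$. Given a finite square grid $\Gamma$, a path is \emph{cellular} if none of its points touches $\Gamma$.

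\begin{lemma}[Cheap Moves]\label{lem:cheap}
The following hold with constants independent of the number of points.
\begin{itemize}
\item[(a)] Moving one point along a graph over either coordinate axis has norm $O(1)$.
\item[(b)] Adding a point to $P$ changes $\phi[P]$ by at most a constant depending only on the compactly supported Hamiltonian $H$.
\item[(c)] A motion inside a convex set containing $m\le M$ points is within $O(m)$ of a store braid.
\item[(d)] Suppose that a cellular path moves points only within given compact convex subsets of the open squares. Adding a stationary point that is joined to $\Gamma$ by a segment missing these sets changes the braid by $O(1)$.
\item[(e)] A generic path that crosses $\Gamma$ a total of $m$ times is within $C_\Gamma m$ of a cellular path whose initial and final configurations each have $m$ extra points.
\end{itemize}
\end{lemma}

\begin{proof}
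(a) A motion over the $x$-axis differs by one push from the motion that passes below all intermediate points, and the braid of the latter is a shift. A motion over the $y$-axis differs by one push from going horizontally far to the right and coming back at the new height.

(b) Let $e$ be a segment from the new point to the reserve. Removing the point along $e$ before the isotopy is homotopic to removing it along $\phi(e)$ afterwards. The curve $\phi(e)$ has bounded length and curvature, so it is a union of boundedly many graphs. Now apply (a).

(c) Up to $O(m)$ straight moves at each end, the motion is a loop in a tiny disk. Carry this cluster along a generic line to the left of all other points, one point at a time. This conjugates the loop to a braid on the first $m$ strands, by a braid of norm $O(m)$.

(d) Bring the point in from the reserve along a grid line and the given segment. This has norm $O(1)$ and commutes with the path.

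(e) Cut $\Gamma$ at finitely many points to get a tree through all the crossing points, and join it to the reserve. Bring $m$ points in along the tree and leave one next to each crossing point. This has norm at most $C_\Gamma m$. It commutes with the path except at the crossings, where the discrepancy is one push of the crossing strand around a subtree. Now let each crossing strand stop just before the grid line, while the point waiting on the other side takes over its trajectory. Each such exchange costs $O(1)$, and the new path is cellular.
\end{proof}

\subsection{Realizing Braids}
A radial flow with non-negative angular velocity turns every vector by more than $-1/2$, since its linearization is a counterclockwise rotation composed with a shear. The same holds for its linear conjugates, because linear maps commute with $-1$. Write $\|F\|=\int_0^1\max|F_t|\,dt$.

\begin{lemma}[Realization]\label{lem:box}
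Consider a path of configurations in the interior of a round disk $B$. After inserting positive full twists, it is homotopic with fixed ends to a path traced by the flow of a Hamiltonian $F$ supported in $B$ such that
\begin{itemize}
\item[(a)] every tangent vector has turning greater than $-1/2$;
\item[(b)] $\|F\|=O(\operatorname{area}B)$ and all trajectories have length $O(\operatorname{diam}B)$.
\end{itemize}
The constants are universal.
\end{lemma}

\begin{proof}
Take a generic point of $B$ as the origin and let $\delta$ be small. We use four stages. First, move each initial point $x$ to $\delta x$ by a counterclockwise half rotation of a thin ellipse around the segment $[\delta x,x]$, cut off just outside. These ellipses are disjoint.

Second, realize the given path by any Hamiltonian isotopy. Follow it by so many full turns of a disk containing its support, cut off radially, that all turning exceeds $-1/2$. Rescale this whole stage by $\delta$. Third, move the points out to their final positions by counterclockwise half rotations as in the first stage.

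Fourth, apply two full turns to a disk containing all the previous supports, cut off radially in $B$. In that disk the total turning exceeds $-3/2+2$, and outside it only the last stage acts. This proves (a). Property (b) holds once $\delta$ is small enough.
\end{proof}

\section{Holomorphic Multisections}\label{sec:curves}

In this section, we extract an exceptional orbit from a quasipositive braid of periodic orbits. Call a Hamiltonian $K$ on $\C$ \emph{regular} if all its periodic orbits are non-degenerate and $K=\mathrm{const}+\theta\pi|w|^2$ outside a compact set, where $\theta>0$ is small and irrational.

\begin{prop}[Extraction]\label{prop:extract}
Let $K$ and $K'$ be regular and equal outside a compact set. Suppose that $K$ has an invariant set of $d$ points with quasipositive braid and mean action $m$. Suppose also that all orbits of $K$ of period at most $d$ have $\rho>0$, and that all orbits of $K'$ have $\rho>1/2$. Then $K'$ has an exceptional orbit of mean action at most $m+\|K-K'\|$.
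\end{prop}

\subsection{Curves}
Write $z=e^{2\pi(s+it)}$. Fix a non-decreasing function $\beta(s)$, equal to $0$ for $s\le-1$ and to $1$ for $s\ge0$. A \emph{datum} for $K$ is a smooth function $Y(z,w)$ such that, outside a compact subset of $\C^2$, the equation $\partial_{\bar z}u=Y(z,u)$ is the Floer equation
\begin{equation}\label{eq:floer}
\partial_su+i(\partial_tu-\beta V_K)=0.
\end{equation}
A \emph{curve} consists of a connected punctured Riemann surface $C$, a proper branched covering $p:C\to\C$, and a map $u:C\to\C$ with
\[
\bar\partial u=Y(p,u)\,d\bar p .
\]
We require that $(p,u)$ be somewhere injective and that each end $e$ converge to a periodic orbit $\gamma_e$. These are pseudoholomorphic curves in $\C^2$. The \emph{degree} $d$ is that of $p$, the \emph{action} is $\sum_e\A(\gamma_e)$, and the mean action is the action divided by $d$. The total ramification is $R=d-\chi(C)$. We put
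\[
c_1(u)=\sum_e\lceil\rho(\gamma_e)\rceil=d+\sum_e\lceil r(\gamma_e)\rceil .
\]

We use the following standard facts. For large $s$, the slice of a curve is an embedded braid whose writhe is bounded above in terms of the $\gamma_e$. By the adjunction formula, this writhe is $R$ plus twice a non-negative count of singularities \cite{Sie,Hut}. So bounding the degree bounds the topology. Where $|u|$ is large, $\log|u|$ is subharmonic, so $u$ is uniformly bounded. The action of a slice increases with $s$ for large $s$, and the action of a curve bounds its energy.

The compactness theorem of \cite{BEHWZ} therefore applies. Given curves of degree $d$ and action $A$ for converging data with a common compact set, a subsequence converges on compact sets to a finite union of curves with multiplicities. The limit has total degree $d$ and total action at most $A$. If the action is $A$, then no energy is lost at infinity.

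\subsection{The Saddle Property}
Fix the genus and the ends. We consider three problems that depend on a real parameter $\tau$.
\begin{itemize}
\item[(I)] The datum varies in a path $Y_\tau$.
\item[(II)] The datum is fixed, there is a marked point $x\in p^{-1}(0)$, and $\re u(x)=\tau$.
\item[(III)] The datum is fixed, there is a single end at a prime positive hyperbolic orbit, and the coefficient of the most slowly decaying eigenfunction in the asymptotic expansion of $u$ equals $\tau$.
\end{itemize}
For closed curves, case (I) of the next lemma is contained in \cite[Thm 4.5.1]{She}.

\begin{lemma}[Saddles]\label{lem:saddle}
Suppose that $c_1\ge1$ in cases (I) and (III), and that $c_1\ge2$ in case (II). For generic data, $\tau$ has no local maximum on the space of solutions. Moreover, for any datum, an immersed curve with simple ramification and $c_1\ge1$ persists under small changes of the datum.
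\end{lemma}

\begin{proof}
{\bf Step 1: The cokernel.} Let $\mathcal D$ be the linearization in $u$, and let $\mathcal L$ be the linearization in $(p,u)$. Both are taken at fixed $\tau$ and include the constraint. At a local maximum of $\tau$, the operator $\mathcal L$ is not onto. So there is a non-zero $(1,0)$-form $\psi$ that annihilates its image under the pairing $\re\int\psi\wedge(\cdot)$. This form solves the transposed equation $\mathcal D^*\psi=0$, which is a linear Cauchy--Riemann equation. In case (II) it may have a simple pole at $x$, with residue in a fixed real line.

On an end, write $\psi=f\cdot(ds+i\,dt)$. By the winding estimates of \cite{HWZ95}, the winding number of $f$ is at most $-\lceil r(\gamma_e)\rceil$. This remains true in case (III). There the constraint allows one more mode for $f$, but at a positive hyperbolic orbit the two eigenvalues adjacent to zero have the same winding. Zeros of $\psi$ count positively, so
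\begin{equation}\label{eq:zeros}
\#\{\text{zeros}\}-\#\{\text{poles}\}\le-\chi(C)-\sum_e\lceil r(\gamma_e)\rceil=R-c_1 .
\end{equation}
Under our hypotheses, $\psi$ thus has fewer than $R$ zeros.

{\bf Step 2: Moving branch points.} Near a ramification point, write $p=\mathrm{const}+\zeta^m$. Let $u_j$ and $\psi_j$ be the coefficients of $\zeta^j$ in the expansions of $u$ and $\psi/d\zeta$. Away from this point, a local variation $\delta p$ is induced by the vector field $Z=\delta p/p'$, cut off outside a small disk. It changes the equation by $-\mathcal D(du(Z))$. By Stokes' theorem, $\psi$ annihilates this variation exactly when $\psi\,du(Z)$ has zero residue.

Taking $Z$ with poles of order one and two gives, at ramification points other than $x$,
\begin{equation}\label{eq:residue}
\psi_0u_1=0,\qquad\text{and also}\qquad \psi_1u_1+2\psi_0u_2=0\quad\text{if }m\ge3.
\end{equation}
If $x$ is ramified, taking $Z=\partial_\zeta$ gives $\psi_{-1}u_1=0$ there.

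For an immersed curve with simple ramification, $u_1\ne0$ at each of the $R$ ramification points. Then \eqref{eq:residue} contradicts \eqref{eq:zeros}, so $\mathcal L$ is onto. This proves the last assertion of the lemma.

{\bf Step 3: Genericity.} For generic data, the linearization in $(\tau,p,u)$ is onto at every solution. Hence $\psi$ spans the cokernel of $\mathcal L$, and it pairs non-trivially with the $\tau$-derivative of the problem. We claim that we can also arrange the following whenever $\psi$ exists: all ramification is simple, $x$ is unramified, and $u_3\ne0$ at each ramification point where $u_1=0$.

Fix a ramification pattern. Consider the tuples $(\tau,p,u,\psi)$ with $\psi\ne0$ that solve both equations, with some prescribed coefficients $u_j$ and $\psi_j$ equal to zero. The universal space of such tuples is cut out transversely. Indeed, on an open set where the curve is an embedded graph and $\psi\ne0$, we can vary $Y$ and its $w$-derivative along the curve independently. This perturbs both equations arbitrarily on that set. By unique continuation, an element of the cokernel is then supported at the finitely many special points. It vanishes there too, because the holomorphic Taylor coefficients of a function can be prescribed independently of the jet of its $\bar\partial$.

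We now count dimensions. The indices of $\mathcal D$ and $\mathcal D^*$ cancel, and the parameter $\tau$ cancels the scaling of $\psi$. Each ramification point other than $x$ contributes one complex parameter, its branch value. By \eqref{eq:residue}, it forces one coefficient to vanish, and two if $m\ge3$. Ramification at $x$ contributes a condition and no parameter, and so does the equation $u_3=0$. Every violation of the claim therefore occurs in negative dimension. The Sard--Smale theorem proves the claim.

{\bf Step 4: The second variation.} By \eqref{eq:zeros} and \eqref{eq:residue}, there is now a simple ramification point with $\psi_0\ne0$, $u_1=0$ and $u_3\ne0$. The equation for $u$ gives
\[
u=u_0+u_2\zeta^2+Y_0\bar\zeta^2+u_3\zeta^3+O(|\zeta|^4),
\]
where $Y_0$ is the value of $Y$ at this point. For $b\in\C$, let $Z$ be the vector field $b/(2\zeta)$, cut off, and let $g_\delta$ be its flow away from the point. The coverings $p_\delta=p\circ g_\delta$ extend across the point as $p+\delta b$. The first two $\delta$-derivatives of $u\circ g_\delta$ are
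\[
v=du(Z)=\mathrm{const}+\tfrac32bu_3\zeta+O(|\zeta|^2),\qquad v'=dv(Z)=\frac{3b^2u_3}{4\zeta}+O(1).
\]
The function $v$ is $C^1$, and $(b,v)$ lies in the kernel of $\mathcal L$.

Away from the point, $(p_\delta,u\circ g_\delta)$ solves the equation. So the second derivative of the equation along $(p_\delta,u+\delta v)$ equals $-\mathcal Dv'$ almost everywhere. By Stokes' theorem, its pairing with $\psi$ is $\re(\kappa\psi_0u_3b^2)$ for a constant $\kappa\ne0$. This takes both signs as $b$ varies. By Step 3 and the implicit function theorem, it is a fixed non-zero multiple of the Hessian of $\tau$ on the manifold of solutions. Hence the solution is not a local maximum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extract}]
By Rudolph \cite{Rud}, a quasipositive braid bounds a smooth complex curve that is simply branched over a disk. Join its boundary to the given orbits by a braid isotopy, and continue by trivial cylinders. The result is embedded, and it is unbranched outside the disk. So it solves the equation for some datum $Y_0$. One of its components has mean action at most $m$.

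We claim that every datum $Y_1$ for $K$ has a curve of degree at most $d$ and mean action at most $m$. All such curves have $c_1\ge1$. Take a generic small perturbation of the segment from $Y_0$ to $Y_1$. The set of $\tau$ for which such a curve exists contains $0$ by Lemma \ref{lem:saddle}, and it is closed by compactness. By case (I) of the lemma, its maximum is $1$. Letting the perturbation tend to zero proves the claim.

Apply this to the Floer equation that uses $K'$ for $s\le L$ and $K$ for $s\ge L+1$, with a monotone linear interpolation in between. Across the interpolation, the mean action of a slice drops by at most $\|K-K'\|$. Letting $L\to\infty$, we obtain a curve for $K'$ of mean action at most $m'=m+\|K-K'\|$. By the argument of the claim, such a curve also exists for a generic datum for $K'$.

Fix this datum. Among the curves of mean action at most $m'$, take those of least degree, and among these take those of least action. By minimality, a limit of such curves is a single curve of the same kind, and no energy is lost. So one of them maximizes $\re u(x)$ over all $x\in p^{-1}(0)$. By case (II), it has $c_1\le1$. Since all orbits have $\rho>1/2$, it has exactly one end, at a prime orbit $\gamma$ with $\rho(\gamma)\le1$.

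If $\rho(\gamma)=1$, then $\gamma$ is positive hyperbolic. Maximizing the asymptotic coefficient over the compact set of minimal curves that end at $\gamma$ then contradicts case (III). Hence $\rho(\gamma)<1$. Finally, if $\gamma$ has period $q$, its writhe is at least $R=q-\chi(C)\ge q-1$.
\end{proof}

\section{The Positivity Criterion}\label{sec:criterion}

In this section, $H$ is admissible and we assume that $\nu(\phi)>\epsilon>0$. We construct the input for Proposition \ref{prop:extract}, and then prove Theorem \ref{thm:criterion}.

\subsection{From Currents To Braids}
Let $S=D\cup\{\infty\}$ be the sphere obtained by collapsing $\partial D$, with the smooth area form $\omega$. The following is the usual relation between curvature and monodromy (cf. \cite[Ch. 9]{Pol}).

\begin{lemma}[Monodromy]\label{lem:monodromy}
Let $\Sigma$ be a closed disk, and let $\Omega$ be a closed $2$-form on $\Sigma\times S$ that is positive on the fibers and has $\Omega^2>0$. Suppose that $\Omega=\omega+\sigma$ near $\Sigma\times\{\infty\}$, where $\sigma$ is a form on $\Sigma$. For every $n>\int\sigma$, the monodromy around $\partial\Sigma$ is generated, with respect to the fiber form, by a Hamiltonian $G\ge-n$ with compact support in $D$.
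\end{lemma}

\begin{proof}
Transport the monodromies around the circles $s=\mathrm{const}$ along a radius to a boundary fiber. They form a Hamiltonian isotopy. Its Hamiltonian is the integral along the circle of $\Omega$, evaluated on the horizontal lifts of $\partial_s$ and $\partial_t$. This is positive, and it equals $\int\sigma(\partial_s,\partial_t)\,dt$ near $\infty$. Subtract this constant and reparametrize time.
\end{proof}

\begin{prop}[Approximation]\label{prop:approx}
There are a $\phi$-invariant probability measure $\mu$ on $\bar D$ and a number $n\ge0$ with
\begin{equation}\label{eq:budget}
\int a\,d\mu+cn\le-\epsilon,
\end{equation}
together with a sequence of braids $b$, on $N\to\infty$ strands, with $\df(b)\le(n+o(1))N$. Each $b$ is traced by a set $P$ under three successive motions: an isotopy $f^t$, the flow $\phi^t$, and an isotopy to a homeomorphism $h$. All three have compact support in $D$. The sets $P$ equidistribute to $\mu$, the total length of their $f^t$-trajectories is $o(N)$, and $h$ tends uniformly to the identity.
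\end{prop}

\begin{proof}
{\bf Step 1: Duality.} Let $\Sigma=\{s\le L\}\subset\C$, and choose an area form $\sigma$ on $\Sigma$ of total area $\epsilon$. Identify $S$ conformally with $\C\cup\{\infty\}$, with coordinate $w$. Equation \eqref{eq:floer} for $H$, written as $\partial_{\bar z}u=Y(z,u)$, defines an almost complex structure $J$ on $\Sigma\times S$. It is the product structure near $\infty$. Put $\Omega_0=\omega+d(\beta H\,dt)$. On a non-vertical $J$-line, regarded as the graph of a differential $du$, we have
\begin{equation}\label{eq:energy}
\Omega_0=\big(|\partial_tu-\beta V_H|^2+\beta'H\big)\,ds\wedge dt .
\end{equation}
So $\Omega_0+\sigma$ tames $J$ near $E=(\partial\Sigma\times S)\cup(\Sigma\times\{\infty\})$.

Since $\nu(\phi)>\epsilon$, Lemma \ref{lem:monodromy} shows that no form $\Omega_0+\sigma+d\vartheta$, with $\vartheta$ supported away from $E$, tames $J$. By the Hahn--Banach theorem, there is a non-zero positive measure $T$ on the space of $J$-lines that satisfies, as a current, $T(d\vartheta)=0$ for all such $\vartheta$ and $T(\Omega_0+\sigma)\le0$. Discarding its part over $E$ preserves these properties. The Skoda--El Mir theorem \cite[Thm III.2.3]{Dem} says that a closed positive current of finite mass stays closed when extended by zero across a complex curve. So $T$ is closed on $\Int\Sigma\times S$.

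Its projection to $\Sigma$ is then a constant multiple of the fundamental current. The constant is non-zero, since $\Omega_0$ is positive on vertical lines. We normalize it to be one. Then $T(\Omega_0)\le-\epsilon$. By \eqref{eq:energy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:flux}
\int_{0\le s\le L}|\partial_tu-V_H|\,ds\,dt\le\sqrt{L\max|H|},
\end{equation}
where the integral is taken over $T$.

{\bf Step 2: Smoothing.} Given $\delta>0$, choose a smooth probability density $\varrho$ on $\C$, supported in $\{|e|<\delta\}$, with $|e|^2\varrho(e)\le\delta$. This is possible because $|e|^{-2}$ is not integrable at the origin. Average $T$ over the maps
\[
(z,w)\mapsto\big(z+e',\,g(w+e)\big).
\]
Here $e$ has density $\varrho$, while $e'\in\C$ and $g\in SO(3)$ have smooth densities supported within $\delta'\ll\delta$ of the identity. Then add $\delta\Omega_0+C\delta\sigma$. This gives a smooth closed form $\Omega$ over $\{s\le L-1\}$, positive on the fibers. We claim that $\Omega^2>0$ if $C=C(L)$ is large.

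At a point, and up to a multiple of $\sigma$ that is at least $(C-O(1))\delta$, the form $\Omega$ is a positive combination of forms
\[
\tfrac i2\,\xi\wedge\bar\xi,\qquad \xi=dw-\kappa_1\,dz-\kappa_2\,d\bar z .
\]
Let $m$ be the total weight. Completing the square, this combination is $m$ times the form with the mean slopes, plus
\[
m\,(\operatorname{Var}\kappa_1-\operatorname{Var}\kappa_2)\,\tfrac i2\,dz\wedge d\bar z .
\]
Our maps are holomorphic for the product structure. Hence $|\kappa_2-Y(z,w)|=O(|e|+\delta')$, and $\kappa_2=0$ near $\infty$. The non-vertical part of $T$ induces a probability measure on almost every fiber. Therefore
\[
m\operatorname{Var}\kappa_2=O\big(\sup|e|^2\varrho+\delta'^2\sup\varrho\big)=O(\delta).
\]
This proves the claim. It also shows that $\Omega$ tames the product structure on a fixed neighborhood of $\infty$. Rescale $\Omega$ so that the fibers have mass one.

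On a slice $\{s\}\times S^1\times S$, let $\alpha_t$ be the fiber forms and let $\partial_t+W_t$ span the kernel of $\Omega$. The field $W$ is the mean of the slopes $\partial_tu$. Let $L\to\infty$, and let $\delta\to0$ quickly enough. By \eqref{eq:flux}, we can choose $s_0\in[1,L-2]$ with
\begin{equation}\label{eq:slice}
\int_0^1\!\!\int|W_t-V_H|\,\alpha_t\,dt=o(1),\qquad\int_{s\le s_0}\Omega\wedge\Omega_0\le-\epsilon+o(1).
\end{equation}
The second estimate uses that \eqref{eq:energy} is non-negative for $s\ge0$.

{\bf Step 3: Back to the disk.} By Fubini's theorem, there is a point $v$ near $\infty$ for which the first integral in \eqref{eq:slice} is still $o(1)$ with the weight $\operatorname{dist}(\cdot,v)^{-1}$. Move $v$ to $\infty$ by an area-preserving map of $S$, taken from a compact family and supported away from $D_1$. The first estimate in \eqref{eq:slice} now holds in the Euclidean metric of $D$.

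Let $\sigma'$ be the restriction of $\Omega$ to the section at $\infty$. Near this section, $\Omega-(\omega+\sigma')=d\vartheta$, where $\vartheta$ vanishes along the section. Replace $\Omega$ by $\Omega-d(\chi\vartheta)$, where $\chi$ is a logarithmic cutoff with tiny support that equals one near the section. Up to an arbitrarily small error, this is a convex combination of two forms taming the same product structure. So it is still symplectic and positive on the fibers. Its coefficients stay bounded as the support shrinks, so \eqref{eq:slice} persists.

Now $W_t$ generates a compactly supported isotopy $g^t$ of $D$ with $g^t_*\alpha_0=\alpha_t$, and Lemma \ref{lem:monodromy} applies to $g^1$. Stokes' theorem gives
\[
\int_{s\le s_0}\Omega\wedge\Omega_0=\int_0^1\!\!\int\big(\lambda(W_t)+H_t\big)\,\alpha_t\,dt+c\int_{s\le s_0}\sigma' .
\]
Put $f^t=(\phi^t)^{-1}g^t$. By \eqref{eq:slice}, the mean length of its trajectories with respect to $\alpha_0$ tends to zero. Along a subsequence, $\alpha_0$ converges to a $\phi$-invariant measure $\mu$, the integral $\int\sigma'$ converges to some $n\ge0$, and \eqref{eq:budget} holds. Apply Lemma \ref{lem:lax} to each $g^1=\phi f^1$ and take a diagonal sequence.
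\end{proof}

\subsection{From Braids To Periodic Orbits}
We next close up the braids of Proposition \ref{prop:approx}.

\begin{prop}[Closing]\label{prop:closing}
For every small $\eta>0$, there is a Hamiltonian $K$, supported in $2D$, with $\|K-H\|=O(\eta)$ and with $\rho>0$ on all its periodic orbits. It has a finite invariant set with quasipositive braid and mean action at most $-\epsilon+O(\sqrt\eta)$.
\end{prop}

\begin{proof}
Constants in $O(\cdot)$ depend only on $H$. The notation $o(N)$ refers to the sequence of Proposition \ref{prop:approx}, with all other choices fixed.

{\bf Step 1: Boxes and squares.} Fix an integer $n_0$ with $\rho_0n_0-C_0>1$. By (A1), the restriction of $\mu$ to $\Int D_1$ is the sum of an aperiodic measure and a measure on countably many periodic orbits. Select finitely many of these orbits, carrying all but $\eta$ of the latter.

By the Rokhlin lemma and the Besicovitch covering theorem, there are finitely many closed round disks $B\subset\Int D_1$, of diameter less than $\eta$, with the following properties. The \emph{levels} $\phi^i(B)$, for $0\le i<n_0$, are all disjoint. They miss the selected orbits, and they carry all but $\eta$ of the aperiodic part.

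Next put a tiny closed round disk $B$ around one point of each selected orbit. If the period is $q$, its levels are $\phi^i(B)$ for $0\le i<q$. We call all these disks \emph{boxes}. We choose them with $\mu$-null boundaries and with all levels disjoint. We can also arrange the following.
\begin{itemize}
\item[($*$)] Along any orbit segment of $\phi$ from a box to a box, every vector has shifted turning greater than $1/2$.
\end{itemize}
For segments of at least $n_0$ steps, this is (A3). If the disks around the selected orbits are small enough, any shorter segment closely follows a multiple of a selected orbit. Along such a multiple, every vector has shifted turning greater than $1/2$. Otherwise, since linear maps commute with $-1$, iteration would give $\rho\le1/2$, contrary to (A2).

Choose the axes so that the four extreme points of $D_1$ are not atoms of $\mu$. Let $\Gamma$ be a generic translate of a very fine square grid. Then $\mu(\Gamma)=0$. By Crofton's formula and Fatou's lemma, the trajectories $f^t(P)$ cross $\Gamma$ only $o(N)$ times along a subsequence.

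An open square $Q$ of positive measure is \emph{inner} if it lies in a level. It is \emph{outer} if it is not contained in $D_1$ and $Q\setminus\Int D_1$ is connected. All other squares are \emph{bad}. If the grid is fine enough, the bad squares have total measure $O(\eta)$. Moreover, the outer squares miss the levels and meet $\Int D_1$ in total measure $O(\eta)$. In each outer square $Q$, choose one more box $B_Q\subset Q\setminus D_1$, whose only level is $B_Q$ itself.

Finally, place a store and a reserve of $\lceil\sqrt\eta N\rceil$ points each, at distance $O(\eta)$ to the left and right of $D$. Put the store in a small box of its own. Property ($*$) still holds, because $\phi^t$ is the identity on the new boxes.

{\bf Step 2: The target configuration.} Let $\mu_1$ be the restriction of $\mu$ to the orbits that meet a box in $D_1$. Enumerate the sets $B\cap Q$, for all boxes $B\subset D_1$ and all squares $Q$. Sort the orbits by the first of these sets in the enumeration that they meet. Kac's formula then writes $\mu_1$ as an integral of counting measures of segments $x,\phi(x),\dots,\phi^{l-1}(x)$, where $x$ and $\phi^l(x)$ lie in the same set $B\cap Q$.

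Sample such segments and perturb them to be disjoint. Add points in the boxes $B_Q$. We obtain finite sets $P'$ whose counting measures, divided by $N$, converge to
\[
\mu'=(1+\eta)\Big(\mu_1+\sum_{Q\text{ outer}}\mu(Q)\,m_Q\Big),
\]
where $m_Q$ is the uniform probability measure on $B_Q$. They have the following properties.
\begin{itemize}
\item[(i)] The sets $P'$ and $\phi(P')$ agree outside the boxes, and they have equally many points in each $B\cap Q$.
\item[(ii)] An inner square $Q$, and the box $B_Q$ of an outer square $Q$, contain at least $(1+\eta/2)\mu(Q)N$ points of $P'$.
\item[(iii)] $\int a\,d\mu'=\int a\,d\mu+O(\eta)$ and $\sum_U|\mu'(U)-\mu(U)|=O(\eta)$, where $U$ runs over the components of the complement of $\Gamma\cup\phi^{-1}(\Gamma)$.
\end{itemize}
For (iii), note that $a$ vanishes outside $\Int D_1$, and that $Q\setminus\Int D_1$ lies in a single component $U$ when $Q$ is outer.

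{\bf Step 3: Making the braid cellular.} In this step we work up to conjugation and multiplication by store braids. Since $h$ is uniformly close to the identity, the Schoenflies theorem gives a factorization $h=h_3h_2h_1$. Here $h_1$ is supported in disjoint small squares around the vertices of $\Gamma$, the map $h_2$ in disjoint thin rectangles along its edges, and $h_3$ in its open squares. The first two supports contain $o(N)$ strands, since $\mu(\Gamma)=0$. So Lemma \ref{lem:cheap}(c) removes $h_1$ and $h_2$ at cost $o(N)$. Lemma \ref{lem:cheap}(e) makes the motion $f^t$ cellular at cost $o(N)$.

By (iii), we can move $f^1(P)$ within the components $U$ to a set $P''$ that differs from $P'$ in $O(\eta N)$ points. Both this motion and its image under $\phi$ are cellular. Thus $b$ is within $o(N)$ of $\phi[P'']$ followed by a bounded number of cellular paths, whose ends match up to $o(N)$ points. By Lemma \ref{lem:cheap}(a) and (d), we may add $o(N)$ points and merge these into one cellular path. It has $(\mu(Q)+o(1))N$ points in each square $Q$.

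Replace $\phi[P'']$ by $\phi[P']$, using Lemma \ref{lem:cheap}(b). Then change the cellular path into one from $\phi(P')$ to $P'$, as follows.
\begin{itemize}
\item In the bad squares, discard the motion by Lemma \ref{lem:cheap}(c). By (i), we can replace it by straight moves of single points within the sets $B\cap Q$.
\item In an inner square, (ii) shows that we only need to add points. They wait near the boundary of the square. Straight moves at both ends correct the positions that do not yet match.
\item In an outer square, first move the ends of the existing strands to points of $P'\cap B_Q$, if they are not already there. This is possible by (ii). Contract their motion into $B_Q$, and then add the missing points. Those outside $B_Q$ stay fixed, and those inside wait near $\partial B_Q$.
\end{itemize}
Altogether $O(\eta N)$ points are added, deleted or moved, so the cost is $O(\eta N)$. The store and the reserve are large enough when $\eta$ is small.

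All motion after $\phi[P']$ now takes place in the levels, and by (i) it is a loop in each level other than a box. A loop in $\phi^i(B)$ performed after $\phi[P']$ equals a loop in $\phi^{i-1}(B)$ performed before it. By repeated cyclic conjugation, we slide all these loops into the boxes. We obtain a closed braid $b'$ on $P'$, the store and the reserve. It consists of the flow $\phi^t$ followed by motions in the boxes, and
\[
\df(b')\le\big(n+O(\eta)\big)N .
\]

{\bf Step 4: The Hamiltonian.} Fix a large $N$. Reparametrize time so that $H$ vanishes on a final time interval. In this interval, realize the motions in the boxes by Lemma \ref{lem:box}. The inserted twists do not increase the defect. Let $\ell$ be the defect of the resulting braid.

Take a thin round annulus that surrounds all the boxes, the reserve and $D$, and encloses area $c+O(\eta)$. Add a radial non-increasing Hamiltonian of height less than $\eta$ that is constant inside the annulus, vanishes outside it, and rotates one of its circles exactly $\ell$ times. This defines $K$. Add one point of that circle to our invariant set. By Lemma \ref{lem:rim}, the braid is now quasipositive.

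The invariant set has $(1+O(\sqrt\eta))N$ points. By (iii), Lemma \ref{lem:box}(b) and \eqref{eq:budget}, its action is at most
\[
N\Big(\int a\,d\mu+O(\eta)\Big)+\ell\big(c+O(\eta)\big)\le N\big(-\epsilon+O(\eta)\big).
\]

It remains to check that $\rho>0$. An orbit that misses the boxes is an orbit of $H$ or of the counterclockwise radial twist. Along any other periodic orbit, each box contributes turning greater than $-1/2$. By ($*$), the segment that follows contributes shifted turning greater than $1/2$. So every vector has positive shifted turning over one circuit, and $\rho>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
It suffices to show that if $\nu(\phi)>\epsilon>\epsilon'>0$, then some exceptional orbit has mean action at most $-\epsilon'$. Take $K$ from Proposition \ref{prop:closing} with $\eta$ small, and let $d$ be the size of its invariant set.

Add to both $K$ and $H$ a small radial function that vanishes on $2D$ and equals $\mathrm{const}+\theta\pi|w|^2$ outside $3D$. Perturb both to be regular, keeping the given braid of $K$, and call the results $K$ and $K'$. For small perturbations, the orbits of $K$ of period at most $d$ still have $\rho>0$, by compactness. Condition (A3) is open, after decreasing $\rho_0$. Together with (A2) and compactness, it shows that all orbits of $K'$ have $\rho>1/2$, and that those with $\rho<1$ have bounded period.

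By Proposition \ref{prop:extract}, $K'$ has an exceptional orbit of mean action at most $-\epsilon'$. Let $K'$ tend to $H$. A subsequence of these orbits converges to an orbit $\gamma$ of $H$ with $\rho\le1$ and mean action at most $-\epsilon'$. It is prime by (A2), so it has the same braid as its approximants. Its action is negative, so it lies in $\Int D_1$ and is non-degenerate. If $\rho(\gamma)=1$, then $\gamma$ would be hyperbolic and its approximants would also have $\rho=1$. Hence $\gamma$ is exceptional.
\end{proof}

\section{Applications}\label{sec:applications}

We now prove Theorem \ref{thm:main}. Let $\Z_k$ act on $\C^2$ by multiplication by $e^{2\pi i/k}$, and let $B(c)$ be the ball of capacity $c$. On the set $\{(z,w):z\ne0\}$, put
\[
t=\frac{k\arg z}{2\pi},\qquad w'=\frac{w\bar z}{|z|},\qquad E=\frac\pi k\big(|z|^2+|w|^2\big).
\]
The standard Liouville form is $\lambda+E\,dt$, where $\lambda$ is taken in the variable $w'$. The generator of $\Z_k$ acts by $t\mapsto t+1$. Any $1$-periodic Hamiltonian $H$ with compact support in $D$ therefore defines an invariant closed $2$-form
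\[
\omega_H=\omega+dH\wedge dt\qquad\text{on }\partial B(c),
\]
which is the standard form near $\{z=0\}$. If $G$ and $H$ have the same time-one map, then the fiberwise map $\phi_G^t(\phi_H^t)^{-1}$ identifies $\omega_H$ with $\omega_G$.

\subsection{The Return Map}
We use the following results about a smooth uniformly convex body $X\subset\C^2$.
\begin{itemize}
\item[(F1)] In a global trivialization of the contact structure, every closed Reeb orbit has rotation number greater than one. The turning of any vector is bounded below by a linear function of time with positive slope, since the linearized flow is a uniformly positive path \cite[\S3]{HWZ98}.
\item[(F2)] An orbit of minimal action has Conley--Zehnder index three \cite[Ch. V]{Ek}. It is unknotted with self-linking number $-1$ \cite{AEK}.
\item[(F3)] If $X$ is $\Z_k$-invariant, an orbit of minimal action $c$ satisfies $\gamma(t+c/k)=e^{2\pi i/k}\gamma(t)$ \cite[Thm 2.3 and its proof]{AK}.
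\item[(F4)] For a dynamically convex contact form on a lens space of order $k$, every $k$-unknotted closed orbit with self-linking number $-1/k$ binds a rational open book whose pages are disk-like global surfaces of section \cite[Cor 1.8]{HS}.
\end{itemize}

\begin{lemma}[Normal Form]\label{lem:normal}
Every $\Z_k$-invariant convex body is a Hausdorff limit of smooth, uniformly convex, $\Z_k$-invariant bodies $X$ with the following property. For $c=\sys(X)$, there is an equivariant orientation-preserving diffeomorphism $\partial X\to\partial B(c)$ that carries the restriction of the symplectic form to some $\omega_H$.
\end{lemma}

\begin{proof}
We may assume that $X$ is smooth and uniformly convex, and that the closed orbits on $M=\partial X/\Z_k$ are non-degenerate with distinct actions. Every closed orbit on $M$ has action at least $c/k$, since its $k$-fold cover lifts to a closed orbit. By (F3), the shortest one, $\gamma_0$, has action exactly $c/k$.

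By (F2), the lift of $\gamma_0$ has rotation number $2-k\theta$ for some $0<\theta<1/k$. Along this lift, consider the frame that winds twice, at constant speed, relative to the global frame $(-\bar w,\bar z)$. By (F3), it descends to $M$. Using it, we obtain symplectic coordinates near $\gamma_0$ in which the form is $\omega+dE\wedge dt$ and the body is
\[
E\le c/k+\theta A+O(|w'|^3),\qquad A=\pi|w'|^2 .
\]
A $C^2$-small perturbation removes the error term near $\gamma_0$ and keeps $\gamma_0$ the unique shortest orbit.

Now replace $A$ by $g(A)$. Here $g$ is convex, constant near zero, equal to $A$ for $A\ge\delta$, and satisfies $Ag''\le\delta$. The change is $C^1$-small and its Hessian is bounded above by $O(\delta)$. So the body stays uniformly convex for small $\delta$. In the modified solid torus, the return map rotates by $-\theta g'\in(-1,0]$ turns. Its only fixed points lie where $g$ is constant. Hence $\gamma_0$ is still a shortest orbit. We keep the letter $c$ for the new systole.

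A tube around $\gamma_0$ is now isomorphic to a tube around $\{z=0\}$ in $\partial B(c)/\Z_k$. This identification respects the Seifert framings of the lifts, since both have self-linking number $-1$. The complement of the tube is finitely covered by a solid torus, so it is a solid torus. Therefore $\gamma_0$ is $k$-unknotted with self-linking number $-1/k$, and (F4) applies.

Slide the pages along the periodic flow in the tube so that they are standard near the binding. A page has area $c$. By Moser's theorem, the identification near its boundary extends to an area-preserving identification of the page with $D$. The return map has compact support in $D$, so it is generated by a compactly supported Hamiltonian $H$. Identifying the two mapping tori gives the diffeomorphism.
\end{proof}

Fix such a body, and fix a closed concentric disk $D_1\subset D$ containing the support of $H$. Near the corresponding solid torus, $\partial X$ is the graph $E=c/k+H$ in symplectic coordinates. So any $C^\infty$-small change of $H$ supported in $D_1$ is realized by a small equivariant change of $X$, which stays uniformly convex. We make such a change so that (A1) holds, keeping $c$ and $D_1$ fixed.

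\begin{lemma}[Exceptional Orbits]\label{lem:fixed}
The Hamiltonian $H$ is admissible, and its exceptional orbits are fixed points.
\end{lemma}

\begin{proof}
Along a segment of $n$ steps, the turning in a global trivialization is $2n/k$ plus the turning in the plane, up to a bounded error. For $H=0$ this is a computation for the Hopf flow. The general case follows because all global trivializations over $S^3$ are homotopic. So (F1) gives (A3).

Let $\gamma$ have period $q$. Applying (F1) to the lift of its $k$-fold cover gives $2q+kr(\gamma)>1$, that is,
\[
\rho(\gamma)>\frac1k+\Big(1-\frac2k\Big)q\ge\frac12 .
\]
This proves (A2). If $k\ge3$ and $q\ge2$, it also gives $\rho>1$, which finishes the proof for $k\ge3$.

Let $k=2$ and let $\gamma$ be exceptional. If $q$ were even, $\gamma$ would lift to a closed orbit of rotation number $\rho<1$, contrary to (F1). So $q$ is odd, and $\gamma$ lifts to a centrally symmetric orbit $\tilde\gamma$ of some period $2T$.

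We claim that no Lagrangian plane $\Lambda$ contains both $\tilde\gamma(0)$ and $\tilde\gamma(t_0)$ with $0<t_0<T$, for any choice of initial point. Let $\Phi_t$ be the linearized flow of the $2$-homogeneous Hamiltonian of $X$ along $\tilde\gamma$. It is a positive path, so all crossings of $\Phi_t\Lambda$ with $\Lambda$ count positively. Their total multiplicity on $[0,mT]$ is $2m\rho+O(1)$. By homogeneity, $\Phi_t\tilde\gamma(0)=\tilde\gamma(t)$. So a plane as above would give crossings at all times in $T\Z$ and in $t_0+T\Z$. This would force $\rho\ge1$, and the claim follows.

We now use the quaternion covering $\partial X\to S^*S^2$ of Chaidez--Tanny \cite{CT}, as in their proof that systoles are Hopf. The preimages of the cotangent fibers lie in Lagrangian planes. By the claim, $\gamma$ projects to a simple closed geodesic in $S^2$. This is isotopic to a great circle, so $\tilde\gamma$ is isotopic to a Hopf fiber and is unknotted.

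On the other hand, in the coordinates $(\arg z,w)$, the knot $\tilde\gamma$ is the closure of a braid on $q$ strands. This braid is the square of the braid of $\gamma$, times a positive full twist. Its writhe is therefore at least $2(q-1)+q(q-1)$. By Bennequin's inequality \cite{Ben}, a braid on $q$ strands whose closure is the unknot has writhe at most $q-1$. Hence $q=1$.
\end{proof}

\subsection{Embedding The Ball}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite{AEK}, we have $c_G\le\sys=c_Z$ on convex bodies in $\R^4$. Capacities are Hausdorff continuous on convex bodies. So it suffices to prove $c_G\ge c$ for a body as in Lemma \ref{lem:normal}.

Fix $\epsilon>0$ with $2k\epsilon<c-\operatorname{area}(D_1)$. Let $X$ and $H$ be the perturbation chosen before Lemma \ref{lem:fixed}, taken so small that $\sys(X)\ge c-k\epsilon$. Since $H^1(M;\R)=0$, a fixed point of $\phi$ with action $\A$ corresponds to a closed orbit on $M$ with action $c/k+\A$. Hence $\A\ge-\epsilon$. By Lemma \ref{lem:fixed} and Theorem \ref{thm:criterion}, $\phi$ is generated by a Hamiltonian $G\ge-2\epsilon$ with compact support in $D$.

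We need the support of $G$ to stay away from $\partial D$ independently of $\epsilon$. Admissibility, actions and exceptional orbits do not depend on the ambient disk. So we may apply Theorem \ref{thm:criterion} in a concentric disk $D'$ with $D_1\subset D'\subset D$ and $\operatorname{area}(D')<c-2k\epsilon$. We thus take $G$ to be supported in $D'$. Then
\[
X_G=\big\{\pi(|z|^2+|w|^2)\le c+kG_t(w')\big\}
\]
is a smooth compact domain diffeomorphic to a ball, where we include the points with $z=0$ and $w\in\bar D$. It contains $B(c-2k\epsilon)$. The symplectic form restricts to $\omega_G$ on its boundary, and $\omega_G$ is isomorphic to $\omega_H$.

By the neighborhood theorem for hypersurfaces, we can glue $X_G$ to the exterior of $X$. The result is a minimal symplectic $4$-manifold that agrees with $\R^4$ outside a star-shaped set. By the theorem of Gromov and McDuff \cite[Thm 9.4.2]{MS}, it is symplectomorphic to $\R^4$, by a map that is the identity outside any prescribed neighborhood of that set. So $B(c-2k\epsilon)$ embeds in every neighborhood of $X$, and $c_G(X)\ge c-2k\epsilon$. Letting $\epsilon$ and the perturbation tend to zero completes the proof.
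\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
Symplectic embeddings preserve volume, so $\vol(X)\ge c_G(X)^2/2=\sys(X)^2/2$.
\end{proof}

\end{document}
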